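\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\conn}{\mathrm{conn}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\ind}{ind}
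\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Involutive Heegaard Floer homology and the Rokhlin invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conjugation map on the Heegaard Floer complex of a $\Z_2$-homology sphere satisfies a second order relation, which also holds in the chains on $\mathrm{Pin}(2)$. It follows that the local equivalence class of an integer homology sphere determines its Rokhlin invariant. We obtain an integer-valued invariant of homology cobordism that lifts the Rokhlin invariant and changes sign with the orientation, and hence a disproof of the triangulation conjecture within Heegaard Floer theory. We also show that a homology sphere of Rokhlin invariant one has infinite order whenever $U$ annihilates its connected Floer homology.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu\colon\Theta^3_\Z\to\Z_2$ be the Rokhlin homomorphism on the homology cobordism group. By \cite{GS,Mat}, there are non-triangulable manifolds in all dimensions $n\ge5$, provided that $\mu$ vanishes on elements of order two. Manolescu \cite{Man} verified this condition by constructing a map $\beta\colon\Theta^3_\Z\to\Z$ that lifts $\mu$ and satisfies $\beta(-Y)=-\beta(Y)$. His construction, like the later one of Lin \cite{Lin}, uses the $\mathrm{Pin}(2)$ symmetry of the Seiberg-Witten equations.

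In Heegaard Floer theory, part of this symmetry is visible as a homotopy involution $\iota$ of $\CF^-(Y)$. Hendricks and Manolescu used $\iota$ to define involutive Heegaard Floer homology, proved its invariance, and extracted two invariants of homology cobordism, $\underline d$ and $\bar d$ \cite[Theorems 1.1 and 1.3]{HM}. They pointed out that these invariants miss $\mu$, and so do not bear on the triangulation conjecture. The passage to $\mathrm{Pin}(2)$ appeared to require naturality of all orders.

The theory has since been sharpened. Hendricks, Manolescu and Zemke \cite{HMZ} introduced the local equivalence class of $(\CF^-(Y),\iota)$, a homology cobordism invariant that determines $\underline d$, $d$ and $\bar d$. From it, Hendricks, Hom and Lidman \cite{HHL}, following Stoffregen \cite{Sto}, obtained a summand $\HF_\conn(Y)$ of $\HF_\red(Y)$, and Dai, Hom, Stoffregen and Truong \cite{DHST} obtained infinitely many homomorphisms to $\Z$. Hendricks, Hom, Stoffregen and Zemke proved surgery formulas and first order naturality \cite{HHSZ1,HHSZ2}. For sums of Seifert spaces, Dai \cite{Dai} related the rank of $\HF_\conn$ to $\mu$ by computing the local class. To our knowledge, no such relation was known in general.

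Here we show that the involutive theory does determine $\mu$. The reason is a new constraint on $\iota$. We work over $\F=\Z_2$ and write $[a,b]=ab+ba$. Let $\Phi$ be the chain map of degree one obtained by differentiating the matrix of $\partial$ with respect to $U$.

\begin{theorem}\label{thm:relation}
Let $Y$ be a $\Z_2$-homology sphere with spin structure $\mathfrak s$. There is an $\F[U]$-linear endomorphism $H$ of $\CF^-(Y,\mathfrak s)$, of degree one, such that
\begin{equation}\label{eq:relation}
[\partial,H]=1+\iota^2\qquad\text{and}\qquad[\iota,H]\simeq\iota\Phi,
\end{equation}
where $\simeq$ denotes $\F[U]$-linear chain homotopy.
\end{theorem}

The first equation can be solved by \cite[Lemma 2.5]{HM}; the content is in the second. For comparison, the cellular chains on $\mathrm{Pin}(2)$ are generated by a vertex $j$ and an edge $s$ with $\partial s=1+j^2$ and $sj=j^3s$; cf.\ \cite{Sto}. Thus $[j,s]=j(s+j^2s)$, and $s+j^2s$ is the fundamental cycle of the circle subgroup.

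For an integer homology sphere, Ozsv\'ath and Szab\'o \cite[Theorem 1.3]{OS03} expressed the Casson invariant as
\begin{equation}\label{eq:casson}
\lambda(Y)=\chi(\HF_\red(Y))-\tfrac12d(Y).
\end{equation}
We define the \emph{connected Casson invariant} by
\[
\lambda_\conn(Y)=\chi(\HF_\conn(Y))-\tfrac12d(Y).
\]

\begin{theorem}\label{thm:rokhlin}
The integer $\lambda_\conn(Y)$ depends only on the local equivalence class of $(\CF^-(Y),\iota)$, and so defines a map $\lambda_\conn\colon\Theta^3_\Z\to\Z$. It satisfies
\[
\lambda_\conn(-Y)=-\lambda_\conn(Y),\qquad \lambda_\conn(Y)\equiv\mu(Y)\pmod2.
\]
In particular, locally equivalent homology spheres have the same Rokhlin invariant.
\end{theorem}

If $Y\#Y$ bounds a homology ball, then $\lambda_\conn(Y)=\lambda_\conn(-Y)$, and hence $\mu(Y)=0$. This recovers Manolescu's theorem without Seiberg-Witten theory.

It is not known whether $\mu$ vanishes on all torsion elements. Infinite order has been established when $\mu=1$ and the reduced Floer homology lies on one side of the Fr{\o}yshov invariant \cite{LRS}, and when $\dim\HF_\conn=1$ \cite{HHL}. We obtain a criterion that restricts neither the gradings nor the rank.

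\begin{corollary}\label{cor:order}
If $Y$ is an integer homology sphere with $\mu(Y)=1$ and $U\cdot\HF_\conn(Y)=0$, then $Y$ has infinite order in $\Theta^3_\Z$. This applies in particular if $\mu(Y)=1$ and $U\cdot\HF_\red(Y)=0$.
\end{corollary}

We do not construct a $\mathrm{Pin}(2)$-equivariant complex, nor do we claim that $H$ is canonical. The proof avoids higher naturality by working on one Heegaard surface at a time, where all choices form a contractible space. We find a Heegaard surface on which the relation $\iota^2\simeq1$ comes from an exact relation among diffeomorphisms. The commutator $[\iota,H]$ is then an obstruction class for a group action, and we compute it on the double of the surface.

Several ingredients are borrowed. The description of $\iota$ by doubling, including a version with an extra basepoint, comes from \cite{Z2,HHSZ1,HHSZ2}. The appearance of $\Phi$ was suggested by \cite{HHSZ2}, where a twist around the basepoint is shown to act on the involutive complex by $1+Q\Phi$, and a link with $\mathrm{Pin}(2)$ is predicted. That paper leaves its $\alpha$- and $\beta$-doubling models unrelated, whereas we need a model that is symmetric in $\alpha$ and $\beta$. Our coherent systems of attaching curves are a simplicial form of the hypercubes of \cite{MO}. The trace in Proposition~\ref{prop:parity} is adapted from the Lefschetz formula in \cite{Z2}; for a related congruence in monopole Floer homology, see \cite{LRS}.

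Section~\ref{sec:algebra} contains the algebra. In Section~\ref{sec:topology} we construct the diffeomorphisms, and in Section~\ref{sec:actions} we let them act on Floer complexes. We prove Theorem~\ref{thm:relation} in Section~\ref{sec:double}, and deduce Theorem~\ref{thm:rokhlin} and Corollary~\ref{cor:order} in Section~\ref{sec:cobordism}.

\section{Homotopy involutions}\label{sec:algebra}

In this section we study the relation \eqref{eq:relation} abstractly. Complexes are graded and free over $\F[U]$, with $\deg U=-2$, and maps are $\F[U]$-linear.

\subsection{The defect}
Let $C$ be homotopy equivalent to a finitely generated complex, and set $M=H_1(\End C)$. Differentiating the equation $[\partial,f]=0$ shows that $\Phi$ commutes up to homotopy with every chain map $f$, so $\Phi$ is a well-defined element of $M$. Let $\iota$ be a chain map of degree zero with $[\partial,H]=1+\iota^2$ for some $H$. Then $[\iota,H]$ is a chain map. Let $M_\iota$ be the quotient of $M$ by the elements $m+\iota m\iota$. Multiplication by $\iota$ descends to $M_\iota$.

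\begin{definition}
The \emph{defect} of $(C,\iota)$ is the class of $\iota[\iota,H]+\Phi$ in $M_\iota$.
\end{definition}

Adding a chain map $m$ to $H$ changes $\iota[\iota,H]\in M$ by $m+\iota m\iota$. Hence the defect is independent of $H$, and it vanishes exactly when \eqref{eq:relation} has a solution.

\begin{lemma}\label{lem:defect}
\textup{(a)} The defect is preserved by homotopy equivalences that intertwine the involutions up to homotopy.

\textup{(b)} If $(C\oplus C',\iota\oplus\iota')$ has zero defect, then so does $(C,\iota)$.

\textup{(c)} Suppose $C$ and $C'$ are finitely generated and $C'$ has odd rank. If $(C\otimes C',\iota\otimes\iota')$ has zero defect, then so does $(C,\iota)$.
\end{lemma}

\begin{proof}
(a) If $\iota'=\iota+[\partial,k]$, put $H'=H+k\iota'+\iota k$. Then $[\partial,H']=1+\iota'^2$ and
\[
[\iota,H]+[\iota',H']=\bigl[\partial,\,[k,H]+k^2\iota'+k\iota k\bigr].
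\]
So the defect depends only on the homotopy class of $\iota$. It is therefore unchanged by adding a contractible summand. The mapping cylinder of a homotopy equivalence is obtained from either of its ends in this way.

(b) Take diagonal blocks in \eqref{eq:relation}.

(c) Let $u=\iota[\iota,H]+\Phi$, and define $u'$ similarly. Using the homotopy $H\otimes\iota'^2+1\otimes H'$, we find that the defect of the product is represented by $u\otimes1+1\otimes u'$. Thus
\[
u\otimes1+1\otimes u'\simeq m+(\iota\otimes\iota')m(\iota\otimes\iota')
\]
for some chain map $m$. Apply the partial trace $\ptr(a\otimes b)=\tr(b)\,a$, which is a chain map. The left side becomes $u$, since $C'$ has odd rank and $u'$ has odd degree. The right side becomes $\ptr(m)+\iota\ptr\bigl(m(1\otimes\iota'^2)\bigr)\iota$, which is homotopic to $\ptr(m)+\iota\ptr(m)\iota$.
\end{proof}

\subsection{A parity constraint}

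\begin{proposition}\label{prop:parity}
Suppose $C$ is finitely generated, $H_*(C)$ is finite dimensional over $\F$, and $(C,\iota)$ has zero defect. Then $\dim_\F H_*(C)$ is even.
\end{proposition}

\begin{proof}
Choose a homogeneous basis $x_i,y_i$ with $\partial x_i=U^{n_i}y_i$. On $C[U^{-1}]$ define $h(y_i)=U^{-n_i}x_i$ and $h(x_i)=0$, so that $[\partial,h]=1$ and $h^2=0$. For $m\in\End C$ of degree one, set
\[
\Tr(m)=U\tr(mh)\in\F.
\]
If $m=[\partial,k]$, then $\tr(mh)=\tr(k)$, which vanishes because $k$ has positive degree. So $\Tr$ is defined on $M$.

We have $\Phi h(y_i)=n_iU^{-1}y_i$. Hence $\Tr(\iota\Phi)=\sum n_ic_i$, where $c_i\in\F$ is the coefficient of $y_i$ in $\iota y_i$. This is the trace of $\iota_*$ on the vector space $H_*(C)$, computed in the basis $U^jy_i$, $0\le j<n_i$. An involution over $\F$ is unipotent, so $\Tr(\iota\Phi)\equiv\dim H_*(C)$.

It remains to show that $\Tr([\iota,H])=0$. Since $[\iota,h]=[\partial,h\iota h]$, we have
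\[
\tr([\iota,H]h)=\tr(H[\iota,h])=\tr\bigl((1+\iota^2)h\iota h\bigr).
\]
As $\iota$ preserves $\ker\partial$, we can write $\iota=a+b$, where $a$ preserves the span of the $x_i$ and the span of the $y_i$, while $b$ maps the first span to the second and kills the second. Then $a$ commutes with $h$, and $b^2=0$. The last trace reduces to $\tr(abhbh)+\tr(bahbh)$, and these two terms are equal.
\end{proof}

\section{Symmetries of Heegaard surfaces}\label{sec:topology}

Throughout this section, $Y_0$ is a $\Z_2$-homology sphere that has $\Sigma(2,3,7)$ as a connected summand. Our goal is the following result.

\begin{proposition}\label{prop:group}
The manifold $Y=Y_0\#Y_0$ has a Heegaard splitting $Y_\alpha\cup_\Sigma Y_\beta$, disjoint coordinate disks $D_p,D_w\subset\Sigma$ centered at points $p,w$, and diffeomorphisms $g_0,\dots,g_n$ of $\Sigma$ such that:
\begin{enumerate}
\item $g_0^2g_1^2\cdots g_n^2$ equals the identity;
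\item each $g_i$ extends to a diffeomorphism of $Y$ isotopic to the identity, which exchanges the handlebodies if $i=0$ and preserves them if $i>0$;
\item on both disks, $g_0(z)=\bar z$, $g_1(z)=-z$, and $g_i(z)=z$ for $i\ge2$.
\end{enumerate}
\end{proposition}

We will often use that, in any group, the subgroup generated by squares contains all commutators.

\subsection{Local mapping classes}
Fix a coordinate ball $B\subset Y_0$. We consider Heegaard surfaces that agree with the plane $\{x_3=0\}$ near $B$, and write $P$ for the part of the surface outside $B$. A mapping class of $P$ rel boundary that extends over both handlebodies determines a mapping class of $Y_0$ rel $B$. For the Dehn twist $\delta$ about $\partial P$, this is the twist $\tw$ about the sphere $\partial B$, whose square is trivial.

As in \cite{FS}, a \emph{bubble} is a subsurface of $P$ of positive genus, cut out by a ball whose boundary meets each handlebody in one disk. By Waldhausen's theorem it is a standard summand. If $T$ is a bubble of genus one, let $P_T$ be the destabilized surface, in which $T$ is replaced by a disk. Dragging this disk around a framed loop in $P_T$ gives a mapping class of $P$, called a \emph{push} of $T$.

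Call a mapping class \emph{local} if it is supported in a bubble, or if it is a push of a genus one bubble $T$ for which $P_T$ also contains a bubble. Local classes extend to diffeomorphisms of $Y_0$ that are isotopic to the identity rel $B$. In the first case this follows from Cerf's theorem on the three-ball, and in the second from the construction.

The next lemma is a stable counterpart of Scharlemann's theorem on the Goeritz group of $S^3$ \cite{Sch}.

\begin{lemma}\label{lem:local}
Let $f$ be a diffeomorphism of $Y_0$ that preserves each handlebody, is the identity near $B$, and is isotopic to $\tw$ rel $B$. After sufficiently many stabilizations in a collar of $\partial P$, we have $f|_P=\delta^kq$ in the mapping class group rel boundary, where $q$ is a product of local classes.
\end{lemma}

\begin{proof}
We use the theorem of Juh\'asz, Thurston and Zemke \cite[Definition 2.32 and Theorem 2.38]{JTZ} for the sutured manifold $(Y_0\setminus B,\partial P)$. A strong Heegaard invariant assigns an object of some category to each isotopy diagram, and an isomorphism to each $\alpha$-equivalence, $\beta$-equivalence, (de)stabilization and diffeomorphism. It must satisfy four axioms: functoriality, commutativity of distinguished rectangles, continuity, and invariance under simple handleswaps. The theorem says that any two sequences of moves between the same embedded diagrams then induce the same isomorphism, provided their diffeomorphisms come from ambient isotopies.

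By an isomorphism of diagrams we will mean an orientation-preserving diffeomorphism of the surfaces that extends over both sides, up to isotopy not fixing the boundary. The local classes generate a normal subgroup $N(\cH)$ of the automorphism group of a diagram $\cH$. For $l\ge2$, let $\cH^l$ be obtained by inserting genus one bubbles at $l$ framed disks. Any two choices of disks are isotopic. The framed braid group of a surface is generated by pushes of single disks and half twists of pairs, and these act by local classes. Thus $\cH^l$ is well-defined up to an isomorphism that is canonical modulo $N$.

An isomorphism $\cH^l\to(\cH')^{l'}$ can be stabilized once more, by inserting a bubble at a disk and at its image. The result is well-defined modulo $N$, and local classes remain local if the disk is chosen near the boundary. We therefore have a groupoid whose objects are diagrams, and whose morphisms from $\cH$ to $\cH'$ form the direct limit of the sets $\mathrm{Iso}(\cH^l,(\cH')^{l'})/N$.

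Assign to each diagram itself, to an $\alpha$- or $\beta$-equivalence the identity of the surface, and to a diffeomorphism its class. To a stabilization $\cH\to\cH'$, which replaces a disk by a punctured torus, assign an isomorphism $\cH^1\to\cH'$ that is the identity outside that torus. It is unique up to a class supported in a bubble. Destabilizations are assigned the inverse morphisms.

Functoriality and continuity are immediate. In a distinguished rectangle, the two composites agree outside the stabilizing tori, so they differ by local classes. The composite around a simple handleswap is a diffeomorphism supported in a bubble of genus two. Hence this is a strong Heegaard invariant.

Rotating $B$ about the $x_3$-axis undoes $\tw$ and preserves the suture. So $f\colon\cH\to f(\cH)$ comes from an ambient isotopy. We can also go from $\cH$ to $f(\cH)$ by an $\alpha$- and a $\beta$-equivalence. By the theorem, the stabilization of $f$ lies in $N(\cH^l)$ for large $l$. Fixing the boundary introduces a power of $\delta$.
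\end{proof}

\begin{lemma}\label{lem:push}
A local push is a product of squares of pushes and of classes supported in bubbles.
\end{lemma}

\begin{proof}
Pushing $T$ is a homomorphism from the fundamental group of the unit tangent bundle of $P_T$. So it suffices to treat loops that span the mod $2$ first homology of this bundle. The fiber gives the twist about $\partial T$. Choose a diagram on $P_T$ with curves $a_0,b_0$ in a genus one bubble and the other curves $\alpha_i,\beta_i$ outside it. Since $H_1(Y_0;\F)=0$, the curves $a_0$, $b_0$ and the band sums $\alpha_i\#a_0$, $\beta_i\#b_0$ span $H_1(P_T;\F)$. Each of these bounds a disk on one side and meets $a_0$ or $b_0$, which bounds on the other side, exactly once. It therefore lies in a genus one bubble, and the push of $T$ along it is supported in a genus two bubble.
\end{proof}

\subsection{Exchanging the handlebodies}
Let $\rho_t$ be the flow on $Y_0$ that rotates a neighborhood of $B$ through the angle $t$ about the $x_1$-axis, cut off in a slightly larger ball. Thus $\rho_{2\pi}$ represents $\tw$.

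\begin{lemma}\label{lem:flip}
There are a splitting of $Y_0$ and a diffeomorphism $r$ exchanging its handlebodies, isotopic to $\rho_\pi$ rel a neighborhood of $B$, such that $r^2|_P=\delta^kq$ with $k$ odd and $q$ a product of local classes.
\end{lemma}

\begin{proof}
Apply the Reidemeister-Singer theorem, rel a neighborhood of $B$, to a splitting and its image under $\rho_\pi$ with the sides relabeled. After stabilizing, this gives $r$, and $r^2$ is isotopic to $\tw$ rel $B$. Now apply Lemma~\ref{lem:local} to $r^2$. We insert the new bubbles in pairs exchanged by $\rho_\pi$, so that $r$ still preserves the surface.

In the mapping class group of $Y_0$ rel $B$ we get $\tw=\tw^k$. It remains to show that $\tw\ne1$. This is a case of a theorem of Hendriks \cite{Hen}, and we include a proof. If $\tw=1$, then a full rotation of $B$ extends to a loop of diffeomorphisms of $Y_0$. The corresponding bundle $E\to S^2$ has a section on which $w_2(TE)$ is nonzero. Since $\pi_1E=\pi_1Y_0$, the degree one map from $Y_0$ to the aspherical manifold $\Sigma(2,3,7)$ extends over $E$. The preimage of a regular value is an oriented surface with trivial normal bundle, so $w_2(TE)$ vanishes on it. It has intersection number one with the fiber. As $H_2(Y_0;\F)=0$, it is homologous to the section mod $2$, a contradiction.
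\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
Glue two copies of $Y_0\setminus B$ by the reflection $x_2\mapsto-x_2$ of $\partial B$. The resulting Heegaard surface $\Sigma$ consists of two copies $P_1,P_2$ of $P$, joined by an annulus. Let $g_0$ be $r$ on the first summand and $r^{-1}$ on the second. The maps $\rho_t$ and $\rho_{-t}$ match along the sphere for every $t$, so $g_0$ is isotopic to the identity of $Y$. It acts on the annulus as a reflection. Center $D_w$ and $D_p$ on one of its fixed arcs, and let $c$ be a core of the annulus separating $P_1\cup D_w$ from $D_p\cup P_2$.

Let $G$ be the group of mapping classes of $\Sigma$, rel neighborhoods of the two disks, that extend to diffeomorphisms of $Y$ preserving each handlebody and isotopic to the identity. Write $\equiv$ for equality modulo products of squares in $G$. With subscripts indicating the summand,
\[
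g_0^2=(\delta_1\delta_2^{-1})^k\,q_1q_2^{-1}.
\]
If $b$ is supported in a bubble of $P$, then $b_1$ and $b_2$ are conjugate in $G$, by an exchange of the two copies of the bubble. Lemma~\ref{lem:push} therefore gives $q_1q_2^{-1}\equiv1$.

Let $\tau_c,\tau_w,\tau_p$ be the twists about $c,\partial D_w,\partial D_p$. The class $\tau_c\delta_1^{-1}$ is obtained by dragging $D_w$ around a parallel of $\partial P_1$, with its tangent framing. In the unit tangent bundle this loop is homologous to $\pm\chi(P_1)$ times the fiber, and $\chi(P_1)$ is odd. Dragging $D_w$ always gives an element of $G$, so $\tau_c\delta_1^{-1}\equiv\tau_w$. Similarly $\tau_c\delta_2^{-1}\equiv\tau_p$. Since $k$ is odd, $g_0^2\equiv\tau_w\tau_p$.

Let $g_1$ rotate both disks through $\pi$, with support near them. Then $g_1^2$ represents $\tau_w\tau_p$, so $g_0^2g_1^2\equiv1$. Choosing representatives, we obtain a product $g_0^2\cdots g_m^2$ in the identity component of the group of compactly supported diffeomorphisms of $\Sigma\setminus(D_p\cup D_w)$. That group is perfect \cite{Thu}, hence generated by squares. Appending further squares makes the product equal to the identity.
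\end{proof}

\section{Group actions on Floer complexes}\label{sec:actions}

From now on
\[
\Gamma=\langle g_0,\dots,g_n\mid g_0^2\cdots g_n^2\rangle.
\]
We will turn an action of $\Gamma$ on a Heegaard surface into a strict action on a model for the Floer complex.

\subsection{Conventions}
Let $S$ be a closed oriented surface with one or two basepoints, each weighted by $U$. An \emph{attaching set} for a handlebody with boundary $S$ is the boundary of a system of disks that cuts it into balls, each containing one basepoint. A pair of handlebodies is \emph{standard} if its union is a connected sum of copies of $S^1\times S^2$.

Every pair below is standard or gives a $\Z_2$-homology sphere. We write $\CF(L,L')$ for the minus complex in the unique self-conjugate $\mathrm{spin}^c$ structure. For a standard pair, the homology is that of a torus with coefficients in $\F[U]$. We denote its top class by $\Theta^+$ and place it in degree zero.

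For weakly admissible tuples of attaching sets we have the polygon maps $m_k$, which satisfy the $A_\infty$ relations; see \cite{Lip,MO,HHSZ1}. The four-manifolds associated to our tuples have $b_2=0$ once their standard boundary components are filled with one-handlebodies. Hence the $\mathrm{spin}^c$ structures that occur are torsion, and the counts are finite. If two attaching sets belong to the same handlebody, multiplication by $\Theta^+$ is the transition map of \cite{JTZ}.

We count curves in the cylindrical setting of \cite{Lip}, allowing the complex structure on $S$ to vary over the polygon. The space of almost complex structures is then contractible and preserved by diffeomorphisms of $S$.

\subsection{The space of choices}
Fix handlebodies $V,V'$ with boundary $S$. A \emph{cell} of bidegree $(k,l)$ consists of:
\begin{enumerate}
\item an admissible tuple $(L_k,\dots,L_0,L'_0,\dots,L'_l)$, with the \emph{left} sets $L_i$ belonging to $V$ and the \emph{right} sets $L'_j$ to $V'$;
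\item generic families of almost complex structures for all subtuples, compatible with degenerations of polygons;
\item chains $\Theta_I\in\CF(L_{\max I},L_{\min I})$ of degree $|I|-2$, for $I\subset\{0,\dots,k\}$ with $|I|\ge2$, and similar chains $\Theta'_J\in\CF(L'_{\min J},L'_{\max J})$.
\end{enumerate}
We require that $\Theta_I$ represent $\Theta^+$ when $|I|=2$, and that
\begin{equation}\label{eq:MC}
\sum m_r(\Theta_{I_r},\dots,\Theta_{I_1})=\sum_{i\in I\setminus\{\min I,\max I\}}\Theta_{I\setminus\{i\}}.
\end{equation}
The first sum is over the subdivisions of $I$ into $r\ge1$ consecutive pieces with $\max I_s=\min I_{s+1}$. We impose the mirror conditions on the $\Theta'_J$.

Taking one copy of $\Delta^k\times\Delta^l$ for each cell, with faces given by deleting attaching sets, we obtain a CW complex $\cX$. Define
\[
\bC=\bC(S;V,V')=\bigoplus_\sigma\CF(L_0,L'_0)\cdot\sigma,
\]
where $\sigma$ runs over the cells and has degree $k+l$. The differential is
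\[
\partial(x\sigma)=\sum_{i,j}\sum m(\Theta_{I_r},\dots,\Theta_{I_1},x,\Theta'_{J_1},\dots,\Theta'_{J_s})\,\sigma_{ij}+\sum_{\sigma'}x\sigma'.
\]
Here the inner sum is over subdivisions of $\{0,\dots,i\}$ and $\{0,\dots,j\}$, which are empty when $i=0$ or $j=0$. The face $\sigma_{ij}$ retains $L_k,\dots,L_i$ and $L'_j,\dots,L'_l$, and $\sigma'$ runs over the faces obtained by deleting one set other than $L_0$ and $L'_0$. The $A_\infty$ relations and \eqref{eq:MC} give $\partial^2=0$.

Thus a vertex $v$ carries a Floer complex $C_v$, and an edge $e$ carries a transition map $F_e$. A two-cell carries a homotopy $G$ between the composites along the two paths from its initial to its final vertex. For a square and a right-hand triangle, respectively,
\begin{equation}\label{eq:G}
G(x)=m_3(\Theta_{01},x,\Theta'_{01}),\qquad G(x)=m_3(x,\Theta'_{01},\Theta'_{12})+m_2(x,\Theta'_{012}).
\end{equation}

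\begin{lemma}\label{lem:contractible}
The space $\cX$ is contractible, and each inclusion $i_v\colon C_v\to\bC$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Given a finite subcomplex, choose a left set $L_\infty$ that forms an admissible tuple with each of its cells. This can be arranged by finger moves into the basepoint regions, as in \cite[Proposition 3.15]{Juh}. Give $L_\infty$ the largest index, and extend the data to the subtuples containing it, by induction on their length and consistently on common faces. There is no obstruction for the almost complex structures. Equation \eqref{eq:MC} prescribes $\partial\Theta_I$ to be a certain cycle of degree $|I|-3$. This cycle is a boundary: for $|I|=3$ because $m_2(\Theta^+,\Theta^+)=\Theta^+$, and for $|I|>3$ because the homology vanishes in positive degrees.

The new cells deform the subcomplex into one whose only left set is $L_\infty$. Repeating the construction on the right contracts it to a vertex. So $\cX$ is contractible. Filtering $\bC$ by the dimension of the cells now shows that $i_v$ is a quasi-isomorphism. Its cokernel is an acyclic complex of free modules over a principal ideal domain, hence contractible.
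\end{proof}

Say that $\Gamma$ \emph{acts on} $(S;V,V')$ if it acts on $S$ fixing the basepoints, orientation-preserving elements preserve $V$ and $V'$, and orientation-reversing elements exchange them. It then acts on cells by pushing forward all the data. For an orientation-reversing element we follow this by the conjugation $\eta$, which reverses the order of the tuple and reflects the polygons. This gives a strict action of $\Gamma$ on $\bC$.

\begin{lemma}\label{lem:action}
In the situation of Proposition~\ref{prop:group}, with basepoint $w$, the action on $\bC(\Sigma;Y_\alpha,Y_\beta)$ satisfies $g_0\simeq\iota$ and $g_i\simeq1$ for $i>0$.
\end{lemma}

\begin{proof}
Since the edges carry transition maps, $g_i$ acts by the usual map of a based diffeomorphism, composed with $\iota$ when $i=0$. A based diffeomorphism that is freely isotopic to the identity comes from a loop $\gamma\in\pi_1(Y,w)$. By \cite[Theorem D]{Z1} it acts as $1+\Phi A_\gamma$, where $A_\gamma$ is the action of $[\gamma]\in H_1(Y;\Z)/\mathrm{Tors}=0$.
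\end{proof}

\subsection{An obstruction class}
Let $W$ be a complex with a strict action of $\Gamma$, and let $\xi\in H_d(W)$ be invariant. Choose a representative $x$ and chains $y_i$ with $\partial y_i=(1+g_i)x$. Put
\[
s_i=g_0^2\cdots g_{i-1}^2(1+g_i),\qquad\text{so that}\qquad\sum s_i(1+g_i)=1+g_0^2\cdots g_n^2=0.
\]
Then $\sum s_iy_i$ is a cycle. Its class in the coinvariants,
\[
\ob(\xi)=\Bigl[\sum s_iy_i\Bigr]\in H_{d+1}(W)_\Gamma,
\]
is independent of the choices and is natural under equivariant chain maps.

\begin{lemma}\label{lem:change}
Suppose $\Gamma$ acts on both $(S;V,V')$ and $(S;V_1,V'_1)$, where $(V_1,V)$ and $(V',V'_1)$ are standard. Then the map $\xi\mapsto m_2(m_2(\Theta^+,\xi),\Theta^+)$ from $H_*\bC(S;V,V')$ to $H_*\bC(S;V_1,V'_1)$ is equivariant and commutes with $\ob$.
\end{lemma}

\begin{proof}
Allow cells in which the left sets belong to $V$ up to some index and to $V_1$ after it, with either group possibly empty, and similarly on the right. These define a $\Gamma$-complex $W$ containing both complexes. Perform the construction of Lemma~\ref{lem:contractible}, with the two new sets belonging to $V_1$ and $V'_1$. Sending $x\sigma$ to $x$ times the cone on $\sigma$, first on the left and then on the right, deforms any finitely supported chain to the new vertex. These homotopies preserve $\bC(S;V_1,V'_1)$, so its inclusion in $W$ is a quasi-isomorphism. The resulting map on homology is the stated one, as we see by following two edges.
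\end{proof}

\subsection{Finite families}
To stretch necks we need to work with finitely many diagrams. Triangulate the closed non-orientable surface with fundamental group $\Gamma$, and order its vertices. Let $K$ be its universal cover, and let $Z$ be the two-skeleton of
\[
\bigcup_{\sigma\subset K}\sigma\times\sigma\subset K\times K,
\]
with the product cell structure. This union deformation retracts to the diagonal, so $Z$ is simply connected. Let $\Gamma$ act diagonally, with the elements that reverse the orientation of $S$ also exchanging the factors. The action on cells is free, with finitely many orbits.

A \emph{family} is an equivariant assignment of cells of $\cX$ to the cells of $Z$, preserving bidegrees and faces. To construct one, we choose a left and a right attaching set for each vertex of $K$, one orbit at a time. We then choose the other data inductively, as in Lemma~\ref{lem:contractible}. The formulas defining $\bC$ give a $\Gamma$-complex $\bC(Z)$ with an equivariant map to $\bC$.

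\begin{lemma}\label{lem:family}
\textup{(a)} A cycle of $\bC(Z)$ supported over the one-skeleton is homologous to a cycle in $C_v$, for any vertex $v$. The same holds after setting $U=0$.

\textup{(b)} If $\varphi\colon\bC(Z)\to W$ is an equivariant chain map, then the induced map $H_*(\bC)\cong H_*(C_v)\to H_*(W)$ is equivariant and commutes with $\ob$.
\end{lemma}

\begin{proof}
The groups $H_*(C_v)$ form a constant local system on $Z$. Part (a) follows from the skeleton filtration, since $Z$ is connected and $H_1(Z)=0$. In (b), the induced map is independent of $v$, hence equivariant. For an invariant class, choose $x\in C_v$ and choose $y_i$ over an edge path from $v$ to $g_iv$. By (a), the cycle $\sum s_iy_i$ is homologous in $\bC(Z)$ to a cycle in $C_v$. The images of that cycle in $\bC$ and $W$ represent the two obstruction classes.
\end{proof}

\section{The doubled surface}\label{sec:double}

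Let $Y$, $\Sigma$ and $\Gamma$ be as in Proposition~\ref{prop:group}, and let $\Sigma_0$ be the complement of a small round disk centered at $p$. Set
\[
V=\Sigma_0\times[0,1],\qquad S=\partial V=\Sigma\#\overline\Sigma.
\]
The basepoints on $S$ are the endpoints $w,\bar w$ of the arc $\gamma=\{w\}\times[0,1]$. Let $V_\alpha$ be the boundary sum of $Y_\alpha$ and its mirror image, and define $V_\beta$ similarly. The pairs $(V_\alpha,V)$ and $(V,V_\beta)$ are standard, while $(V_\alpha,V_\beta)$ gives $Y\#{-Y}$. Letting $\Gamma$ act trivially on $[0,1]$, we obtain three $\Gamma$-complexes:
\[
\bC=\bC(\Sigma;Y_\alpha,Y_\beta),\qquad\bD=\bC(S;V,V),\qquad\bE=\bC(S;V_\alpha,V_\beta).
\]
We will compute an obstruction in $\bD$ and transport it, through $\bE$, to $\End\bC$ with the conjugation action.

\subsection{A nonzero obstruction}
Let $A_\gamma$ be the relative homology map of \cite[Section 5]{Z1}. It counts disks weighted by the intersection number of their left boundary with a path on $S$ representing $\gamma$. Set $\Theta^-=A_\gamma\Theta^+\in H_{-1}(\bD)$.

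\begin{proposition}\label{prop:nonzero}
The class $\Theta^-$ is invariant, and $\ob(\Theta^-)=\Theta^+$.
\end{proposition}

\begin{proof}
Setting $U=0$ does not change $H_0(\bD)$ or $H_{-1}(\bD)$, so we work with the hat version.

Choose a family in which every attaching set has the following form. One \emph{small} curve is a round circle in $D_w$ enclosing $w$, and all these circles have the same radius. The remaining \emph{large} curves are doubles of arcs that cut $\Sigma_0$ into a disk and avoid $D_w$. We isotope them in the complement of $D_w\cup\{\bar w\}$ to be admissible with respect to $\bar w$. The full tuples are then admissible, because a periodic domain that involves only small curves has signed area zero. Let $W$ be the hat version of $\bD(Z)$.

The large curves of any two sets, with the points $w$ and $\bar w$, represent the double of $\gamma$, which is an unknot in $V\cup V$. For a generator $x$, delete its component on the small curves, and let $a(x)=\frac12(\gr_{\bar w}-\gr_w)\in\Z$ be the Alexander grading of what remains. Here both gradings are normalized by the top class. The function $a$ is invariant under diffeomorphisms and under $\eta$.

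Let $\psi$ be a polygon avoiding both basepoints. Its boundary on the small curves is a loop, whose winding number about $w$ is, up to sign, the multiplicity of $\psi$ along $\partial D_w$. Delete the small curves and subtract the index formulas for $\gr_w$ and $\gr_{\bar w}$. We obtain
\begin{equation}\label{eq:winding}
\text{winding number of }\psi\equiv\sum_{\text{corners }x}a(x)\pmod2.
\end{equation}

Consider the connected double cover of $D_w\setminus\{w\}$, with deck transformation $t$. Define $\widetilde W$ by replacing each generator $x\sigma$ of $W$ by two generators, one for each lift of the small component of $x$. A polygon in the differential transports this lift along its left boundary, and then applies $t^{a(\theta)}$ for each left-hand input generator $\theta$. The face terms keep the lift. This rule is multiplicative under strip breaking. By \eqref{eq:winding}, it is unchanged when a polygon with only left boundary splits off, and it is plainly unchanged when one splits off on the right. Hence $\partial^2=0$ on $\widetilde W$. With $\epsilon=1+t$, we have an exact sequence
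\[
0\to W\xrightarrow{\ \epsilon\ }\widetilde W\to W\to0.
\]
Over a vertex, the connecting map weights a disk by the intersection of its left boundary with a ray from $w$ in $D_w$. Extend the ray to a path ending at $\bar w$ that avoids the large left curves. This path is homotopic to $\gamma$ in $V$, so the connecting map is $A_\gamma$.

Next we lift the generators of $\Gamma$. In the coordinate $\zeta=\sqrt z$, lift $g_0$ to $\zeta\mapsto\bar\zeta$, lift $g_1$ to $\zeta\mapsto\sqrt{-1}\,\zeta$, and lift the others to the identity. For $i>0$ this defines a chain automorphism $\tilde g_i$ of $\widetilde W$. The element $g_0$ exchanges left and right. By \eqref{eq:winding}, the left and right transport rules for a polygon from $x$ to $y$ differ by $t^{a(x)+a(y)}$. Thus we get a chain automorphism $\tilde g_0$ by composing the lift of $g_0$ with $t^{a(x)}$ on the generators over $x$. This extra factor cancels in $\tilde g_0^2$, so
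\begin{equation}\label{eq:deck}
\tilde g_0^2\tilde g_1^2\cdots\tilde g_n^2=t.
\end{equation}
The existence of the lifts shows that the connecting map is equivariant, so $\Theta^-$ is invariant.

Let $x$ represent $\Theta^+$ at a vertex, and choose $y_i$ over the one-skeleton with $\partial y_i=(1+g_i)x$. The homology at a vertex vanishes in degree one, so Lemma~\ref{lem:family}(a) gives $u$ with $\partial u=\sum s_iy_i$. Lift these chains to $\widetilde W$, form $\tilde s_i$ from the $\tilde g_i$, and write
\[
\partial\tilde x=\epsilon x',\qquad\partial\tilde y_i=(1+\tilde g_i)\tilde x+\epsilon y'_i,\qquad\partial\tilde u=\sum\tilde s_i\tilde y_i+\epsilon u'.
\]
Then $x'$ represents $\Theta^-$. Applying $\partial$ to the second equation gives $\partial y'_i=(1+g_i)x'$. Applying it to the third, and using \eqref{eq:deck}, gives $\sum s_iy'_i=x+\partial u'$. This is the desired identity.
\end{proof}

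\subsection{Separating the two halves}
Choose families for the splitting of $Y$ and for its mirror image on $\overline\Sigma$. We require that the curves avoid $D_p$, that the almost complex structures be standard there, and that the second family be generic with respect to the first. Primes will denote objects on $\overline\Sigma$. Let $m_k^\sqcup$ be the polygon maps on $\Sigma\sqcup\overline\Sigma$. Thus $m_1^\sqcup$ is the tensor product differential, $m_2^\sqcup=m_2\otimes m'_2$, and $m_3^\sqcup$ counts pairs of quadrilaterals of total Maslov index $-1$ with the same conformal modulus.

Write $S=\Sigma\#S^2\#\overline\Sigma$, with necks at the poles of $S^2$. Add to each attaching set a generic great circle near the equator, equivariantly. Two such circles meet in points $\theta^+,\theta^-$ of degrees $0,-1$. The three-handle map is
\[
\pi(z\theta^-)=z,\qquad\pi(z\theta^+)=0,
\]
where $z$ is a generator on the disjoint union.

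\begin{lemma}\label{lem:neck}
For sufficiently long necks, the tuples in this family satisfy
\begin{align*}
m_k(z_1\theta^+,\dots,z_k\theta^+)&=m_k^\sqcup(z_1,\dots,z_k)\,\theta^+&&(k\le2),\\
\pi\,m_k(z_1\theta^+,\dots,x,\dots,z_k\theta^+)&=m_k^\sqcup(z_1,\dots,\pi x,\dots,z_k)&&(k\le3).
\end{align*}
\end{lemma}

\begin{proof}
For $k\le2$ these are the disk and triangle counts for one- and three-handles in \cite[Section 8]{Z1}. For $k=3$ we use the same degeneration and gluing; compare the treatment of stabilizations in \cite{HHSZ1}. Up to the action of $\Gamma$, only finitely many classes are involved.

Write a class with output containing $\theta^-$ as $\psi\#\psi_0\#\psi'$, where $\psi_0$ lies on the sphere and has multiplicities $n_1,n_2$ at the poles. Let $\nu=0$ if $x$ contains $\theta^-$, and $\nu=1$ if it contains $\theta^+$. Then $\ind(\psi_0)=\nu+2n_1+2n_2$, so
\[
\ind(\psi\#\psi_0\#\psi')=\ind(\psi)+\ind(\psi')+\nu.
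\]
Suppose this equals $-1$, and the class has representatives for arbitrarily long necks. In the limit we obtain possibly broken representatives of $\psi$ and $\psi'$ with the same modulus. Each has index at least $-1$. Curves of index $-1$ occur at finitely many interior moduli, and by genericity these moduli are different on the two surfaces. This excludes $\nu=1$. When $\nu=0$, it shows that the limit is an unbroken pair $(u,u')$ of the kind counted by $m_3^\sqcup$.

By gluing, the contribution of $(u,u')$ is the number of quadrilaterals on the sphere with the given corners and modulus, whose preimages of the poles are the divisors prescribed by $u$ and $u'$. Deform the modulus to that of a union of two triangles, keeping the divisor points distinct and away from the boundary and the node. Apart from the two ends of the deformation, the resulting one-manifold has ends only where a bigon missing both poles splits off. These cancel in pairs, since there are two such bigons from $\theta^+$ to $\theta^-$. The number is therefore a product of two of the corresponding counts for triangles. Each of these is $1$ mod $2$, by the model computation underlying the case $k=2$.
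\end{proof}

For homotopies $h\colon f_0\simeq f_1$ and $h'\colon f'_0\simeq f'_1$, put
\[
h\boxtimes h'=h\otimes f'_1+f_0\otimes h'.
\]
This is a homotopy from $f_0\otimes f'_0$ to $f_1\otimes f'_1$. The operation respects composition with chain maps. It also respects concatenation up to homotopy: for successive homotopies $h_1,h_2$ and $h'_1,h'_2$, the discrepancy is $[\partial,h_1\otimes h'_2]$.

We complete the family on $S$ as follows. For $|I|=2$, take the tensor product of the chains on the two surfaces, times $\theta^+$. For $|I|=3$, view those chains as homotopies between cycles, and take their $\boxtimes$-product times $\theta^+$. Lemma~\ref{lem:neck} shows that \eqref{eq:MC} holds.

Reversing time in the strips identifies a complex on $\overline\Sigma$ with the dual of the complex on $\Sigma$ having the same curves. Thus $C_v\otimes C'_v$ is a model for $\End\bC$.

\begin{proposition}\label{prop:separate}
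The map $H_*(\bE)\to H_*(\End\bC)$ induced by $\pi$ is equivariant and commutes with $\ob$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:family}(b), it suffices to extend this map to an equivariant chain map from $\bE(Z)$ to $\bC\otimes\bC^*\subset\End\bC$. Such a map consists of chain maps $\varphi_v$, homotopies $\varphi_e\colon\varphi_v\simeq\varphi_{v'}F_e$ for the edges $e\colon v\to v'$, and a further homotopy for each two-cell. The last of these identifies the sum of the homotopies along the two boundary paths with $\varphi_{v''}G$, where $v''$ is the final vertex. Since $\Gamma$ acts freely on cells, all choices can be made on orbit representatives.

By Lemma~\ref{lem:neck}, $\pi$ strictly intertwines the maps $\partial$, $F_e$ and $G$ on $S$ with those on the disjoint union. There, the edge maps are $F_e\otimes F'_e$. We claim that the two-cell maps satisfy
\begin{equation}\label{eq:tensor}
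G^\sqcup\simeq G\boxtimes G'.
\end{equation}
For a square, identify the space of moduli with $(0,1)$, and let $f_0,f_1$ be the composites of triangle maps at its ends. Let $R$ count pairs $(u,u')$ of index $-1$ quadrilaterals for which $u$ has the smaller modulus. Consider the one-manifold of pairs of total index $-1$ satisfying the same inequality. Its ends occur when the moduli agree, when the first tends to $0$, when the second tends to $1$, or when a strip breaks off. Hence
\[
G^\sqcup+f_0\otimes G'+G\otimes f'_1=[\partial,R].
\]
For a triangle, \eqref{eq:G} exhibits $G$ as a concatenation of two homotopies. The same argument applies to the $m_3$ term, and the $m_2$ term is a $\boxtimes$-product by construction. This proves \eqref{eq:tensor}.

The first family comes with an equivariant chain map $i\colon\bC(Z)\to\bC$. We need a similar map $j\colon\bC'(Z)\to\bC^*$. Reversing time turns each cell $\sigma$ of the second family into a cell $\bar\sigma$ on $\Sigma$, with the left sets and the right sets each listed in the opposite order. This commutes with $\Gamma$, and replaces $\partial$, $F'_e$ and $G'$ by their transposes. Thus the homotopy equivalences $i_{\bar v}^*\colon\bC^*\to C'_v$ come with homotopies $F'_ei_{\bar v}^*\simeq i_{\bar v'}^*$, compatible with $G'$ over the two-cells.

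Choose inverses $j_v$ and homotopies $j_vi_{\bar v}^*\simeq1$. Since $i_{\bar v}^*$ is an equivalence, there is a homotopy $j_e\colon j_v\simeq j_{v'}F'_e$ whose composite with $i_{\bar v}^*$ is homotopic to the concatenation
\[
j_vi_{\bar v}^*\simeq1\simeq j_{v'}i_{\bar v'}^*\simeq j_{v'}F'_ei_{\bar v}^*.
\]
The condition over a two-cell holds after composing with $i_{\bar v}^*$, and so it holds. This defines $j$.

Finally, take $\varphi_v=(i_v\otimes j_v)\pi$ and $\varphi_e=(i_e\boxtimes j_e)\pi$. The homotopies over the two-cells exist by \eqref{eq:tensor} and the properties of $\boxtimes$.
\end{proof}

\subsection{Proof of the relation}
Let $\Psi\colon H_*(\bD)\to H_*(\End\bC)$ be the composite of the maps in Lemma~\ref{lem:change} and Proposition~\ref{prop:separate}. The next lemma is a form of the doubling model of \cite{HHSZ1}. It concerns only homotopy classes of maps.

\begin{lemma}\label{lem:identify}
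We have $\Psi(\Theta^-)=\iota$ and $\Psi(\Theta^+)=\Phi\iota$.
\end{lemma}

\begin{proof}
By the construction of graph cobordism maps in \cite{Z1}, the class $A_\gamma\Theta^+$ is the invariant of the one-handlebody $V\times[-1,1]$ with the arc $\gamma\times\{0\}$. Surgery on the curves $\alpha_i\times\{\frac12\}\subset V$, with the surface framing, turns $V$ into $V_\alpha$. The same holds for $\beta$. The two multiplications in Lemma~\ref{lem:change} are the corresponding two-handle maps \cite[Sections 4.1 and 5.2]{OS06}. Attaching these handles produces $(Y\setminus B^3)\times[0,1]$, and $\pi$ is the map for the remaining three-handle.

Thus $\Psi(\Theta^-)$ is the invariant of $(Y\times[0,1],\{w\}\times[0,1])$, viewed as a cobordism from $\emptyset$ to $Y\sqcup-Y$. By \cite[Theorem 1.6]{Z2}, this invariant is the cotrace
\[
\sum_{\mathbf x}\mathbf x\otimes\mathbf x\in\CF(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)\otimes\CF(\Sigma,\boldsymbol\beta,\boldsymbol\alpha).
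\]
Our diagram for $-Y$ is instead $(\overline\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$, so the second factor must be transported by the transition map. Our identification of its complex with the dual of $\CF(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ then applies $\eta$. The composite of these two maps is the involution of $-Y$, which is the transpose of $\iota$ by \cite[Section 4.2]{HM}. Hence $\Psi(\Theta^-)=\iota$.

Now keep separate variables $U_w,U_{\bar w}$, and let $\Phi_w$ be the derivative of $\partial$ with respect to $U_w$, evaluated at $U_w=U_{\bar w}=U$. Differentiating the relation $[\partial,A_\gamma]=U_w+U_{\bar w}$ of \cite[Section 5]{Z1} gives $[\Phi_w,A_\gamma]\simeq1$. Since $\Phi_w\Theta^+=0$ for degree reasons, $\Theta^+=\Phi_w\Theta^-$. The handle maps are defined over both variables, so they commute with $\Phi_w$ up to homotopy. On the complex of $Y\sqcup-Y$ we have $\Phi_w=\Phi\otimes1$, which proves the second formula.
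\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relation}]
First let $Y$ be as in Proposition~\ref{prop:group}. By Lemma~\ref{lem:action}, the coinvariants of $\Gamma$ on $M=H_1(\End\bC)$ are $M_\iota$. The map $\Psi$ commutes with $\ob$, so Proposition~\ref{prop:nonzero} and Lemma~\ref{lem:identify} give
\begin{equation}\label{eq:ob}
\ob(\iota)=\Phi\iota\in M_\iota.
\end{equation}

We now compute $\ob(\iota)$ from the representative $g_0$. For an automorphism $g$ of $\bC$ and a homotopy $k$ with $[\partial,k]=1+g$, set $y(g,k)=[k,g_0]g^{-1}$. Its boundary is $g_0+gg_0g^{-1}$, and
\[
y(gg',kg'+k')=y(g,k)+g\,y(g',k')\,g^{-1}+\bigl[\partial,\,k[k',g_0](gg')^{-1}\bigr].
\]
In the definition of $\ob$, take $y_0=0$ and $y_i=y(g_i,k_i)$ for $i>0$, where $k_i$ is provided by Lemma~\ref{lem:action}. Since $g_1^2\cdots g_n^2=g_0^{-2}$, repeated use of the last identity shows that $\sum s_iy_i$ is homologous to
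\[
g_0^2\,y(g_0^{-2},k)\,g_0^{-2}=[g_0,g_0^2k]
\]
for some $k$ with $[\partial,k]=1+g_0^{-2}$. The map $H=g_0^2k$ satisfies $[\partial,H]=1+g_0^2$. Comparing with \eqref{eq:ob}, we see that $(\bC,g_0)$ has zero defect. By Lemma~\ref{lem:defect}(a), so does $(\CF^-(Y,\mathfrak s),\iota)$.

Now let $Y$ be any $\Z_2$-homology sphere, and put $Y_0=Y\#\Sigma(2,3,7)$. We have proved the theorem for $Y_0\#Y_0=Y\#Y'$, where $Y'=\Sigma(2,3,7)\#Y_0$. By \cite[Theorem 1.1]{HMZ}, the complex of this sum is equivalent to the tensor product of those of $Y$ and $Y'$, with the involution $\iota\otimes\iota'$. The complex of $Y'$ has odd rank, because its homology has rank one over $\F[U]$. Lemma~\ref{lem:defect}(c) completes the proof.
\end{proof}

\section{Homology cobordism}\label{sec:cobordism}

Recall that a \emph{local map} is a grading-preserving chain map that commutes with $\iota$ up to homotopy and induces an isomorphism on $U^{-1}H_*$. Two complexes are locally equivalent if there are local maps in both directions. Homology cobordant manifolds have locally equivalent complexes \cite{HMZ}.

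We use the following results from \cite[Sections 3 and 4]{HHL}. There is a homotopy equivalence
\begin{equation}\label{eq:split}
(\CF^-(Y,\mathfrak s),\iota)\simeq(C_\conn,\iota_\conn)\oplus(A,\iota_A),
\end{equation}
where $H_*(A)$ is finite dimensional and $C_\conn$ depends only on the local equivalence class. The module $\HF_\conn(Y)$ is the torsion in $H_*(C_\conn)$, graded as a summand of $\HF_\red(Y)$. Reversing the orientation replaces $C_\conn$ by its dual, up to an even grading shift.

\begin{proof}[Proof of Theorem~\ref{thm:rokhlin}]
Both $d$ and $\HF_\conn$ depend only on the local class, so the same is true of $\lambda_\conn$. Dualizing a summand $\partial x=U^ny$ gives $\partial y^*=U^nx^*$, and $x$ and $y$ have degrees of opposite parity. Hence $\chi(\HF_\conn)$ changes sign with the orientation, as does $d$.

By Theorem~\ref{thm:relation} and Lemma~\ref{lem:defect}, the summand $(A,\iota_A)$ in \eqref{eq:split} has zero defect. By Proposition~\ref{prop:parity}, $\dim H_*(A)$ is even. Therefore
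\[
\dim\HF_\conn(Y)\equiv\dim\HF_\red(Y)\pmod2.
\]
Now \eqref{eq:casson} gives $\lambda_\conn(Y)\equiv\lambda(Y)\pmod 2$, and the Casson invariant reduces to $\mu(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Suppose $Y$ has finite order, so that $d(Y)=0$. Let $(C,\iota)$ be a model for its connected complex with $\partial C\subset UC$. An \emph{almost local map} is defined like a local map, except that it need only commute with $\iota$ up to homotopy modulo $U$. The resulting group of almost local classes receives a homomorphism from $\Theta^3_\Z$ and is totally ordered \cite[Section 3]{DHST}, hence torsion-free. So there are almost local maps in both directions between $C$ and the complex $\F[U]$ of $S^3$.

Let $x\in C$ be the image of the generator. Then $(1+\iota)x=Uy$ for some chain $y$, which must be a cycle. Since $\iota$ acts trivially on $U^{-1}H_*(C)$, the class of $y$ is torsion. By hypothesis $U[y]=0$, so our map $\F[U]\to C$ is local. The torsion in the homology of the dual complex is also annihilated by $U$, so the same argument gives a local map $C\to\F[U]$. Thus $Y$ is locally equivalent to $S^3$. Theorem~\ref{thm:rokhlin} now gives $\mu(Y)=0$, a contradiction.
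\end{proof}

\end{document}
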